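\documentclass[10pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\supp}{{\rm supp}\,}

\begin{document}
\baselineskip 13pt

\title[Time-dependent gauge equivalence]{Gauge Equivalence and Inverse Scattering
for Time-Dependent Potentials and Moving Obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators in $\R^n$, $n\geq2$, with long-range magnetic
potentials, whose obstacles, metric and electromagnetic potentials vary during a bounded
interval of time. If the time dependence is of Gevrey order less than $2$, the scattering
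operator determines all of them up to gauge. No convexity, nontrapping or analyticity is
assumed. The result is derived from a local theorem: on a manifold of arbitrary geometry,
the propagator observed on any open set during any time interval determines the manifold
and the time-dependent Hamiltonian during that interval.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a connected domain with smooth boundary and bounded
complement, and let
$$
H_\infty=(-i\nabla_x-A_\infty(x))^2+V_\infty(x)
$$
be a Schr\"odinger operator in $\Omega$ with Dirichlet boundary condition and real
potentials in $C^\infty(\overline\Omega)$. We take the class of potentials studied by Eskin
and Isozaki \cite{EI11}. Thus $A_\infty=A_0+A_1$ for large $|x|$, where $A_0$ is smooth away
from $0$ and homogeneous of degree $-1$, $x\cdot A_0=0$, and, for some $\e_0>0$,
\begin{equation}\label{eq:1.1}
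|\partial^\alpha V_\infty|+|\partial^\alpha A_1|\leq C_\alpha\langle x\rangle^{-1-\e_0-|\alpha|},
\qquad
|\partial^\alpha(x\cdot A_\infty)|\leq C_\alpha\langle x\rangle^{-1-|\alpha|}.
\end{equation}
Put $H_0=-\Delta$, and let $r_\Omega$ be the restriction to $\Omega$. The wave operators
$W_\pm=\mbox{s-}\lim_{t\to\pm\infty}e^{itH_\infty}r_\Omega e^{-itH_0}$ exist, and their common
range is the spectral subspace of $H_\infty$ for $(0,\infty)$ (cf. \cite{LT87},
\cite{EIO10}, \cite{EI11}).

In this paper the scatterer is allowed to change in time. We first describe the operators
on a fixed manifold. Let $M$ be a connected smooth manifold of dimension $n\geq2$ with smooth,
possibly empty, boundary and interior $M^\circ$. We suppose that $M$ is compact, or is the
union of a compact set and an end $\{x\in\R^n:|x|>R\}$. Fix a smooth positive density $dm$.
Given a metric $g(t)$, a real one-form $A(t)$ and a real function $V(t)$, let $H(t)$ be the
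operator in $L^2(M,dm)$ defined by the form
\begin{equation}\label{eq:1.2}
\int_M\left(|du-iA(t)u|_{g(t)}^2+V(t)|u|^2\right)dm,\qquad u\in H^1_0(M).
\end{equation}

\begin{definition}
We call $H(t)$ {\it admissible} if there is $\sigma_0<2$ such that each coefficient $c$ of
$g^{-1},A,V$ satisfies, in local coordinates and on compact subsets of $\R\times M$,
\begin{equation}\label{eq:1.3}
|\partial_t^j\partial_x^\alpha c(t,x)|\leq C_\alpha^{j+1}(j!)^{\sigma_0},\qquad\forall j,\alpha.
\end{equation}
On the end, if there is one, we require that $g$ and $dm$ be Euclidean, and that $A,V$ be
independent of $t$ and bounded with all derivatives.
\end{definition}

Only smoothness is required in $x$. Since $\sigma_0>1$ is allowed, the fields can be
switched on and off. The domain $\cD=H^2\cap H_0^1$ of $H(t)$ is independent of $t$. Hence the
equation $(D_t+H(t))u=0$, where $D_t=-i\partial_t$, has a unitary propagator $U(t,t')$
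preserving $\cD$ (cf. \cite{Ka53}).

Now let $\Omega(t)=\Psi_t(\Omega)$, where $\Psi_t$ is a smooth family of diffeomorphisms of
$\R^n$ equal to the identity for $|x|\geq R$. We suppose that $\Omega\supset\{|x|\geq R\}$, and
that $\Omega(t)=\Omega$ for $|t|\geq T$. Let $H(t)$ be given by (\ref{eq:1.2}) in $\Omega(t)$, with
$dm=dx$ and with the coefficients of $H_\infty$ when $|t|\geq T$ or $|x|\geq R$. The unitary
change of variables by $\Psi_t$ turns $D_t+H(t)$ into an operator of the same form on
$\overline\Omega$. If the latter is admissible, we call $(\Omega(t),H(t))$ a
{\it time-dependent scatterer}. This is so if the obstacle is at rest and (\ref{eq:1.3})
holds. It is also so if $\Psi_t(x)$ and the coefficients are of Gevrey order $\sigma_0$ in
$(t,x)$. The scattering operator is
\begin{equation}\label{eq:1.4}
S=W_+^*\,e^{iTH_\infty}\,U(T,-T)\,e^{iTH_\infty}\,W_- .
\end{equation}
It need not be unitary, because a particle may be captured in a bound state.

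\begin{definition}
A {\it gauge transformation} is a family of unitary operators
\begin{equation}\label{eq:1.5}
(Z(t)u)(\Phi_t(x))=\gamma(t,x)u(x),
\end{equation}
where the $\Phi_t$ are diffeomorphisms, and $\Phi$ and $\gamma$ are smooth in $(t,x)$ up to the
boundary. Two Hamiltonians are {\it gauge equivalent} if
\begin{equation}\label{eq:1.6}
Z\,(D_t+H^{(1)}(t))=(D_t+H^{(2)}(t))\,Z .
\end{equation}
For time-dependent scatterers we require in addition that, when $|t|\geq T$ or $|x|>R$,
$\Phi_t$ be the identity and $\gamma$ be a function $\gamma_\infty(x)$ tending to $1$ at infinity.
\end{definition}

If $\Phi_t$ is the identity for all $t$, then (\ref{eq:1.6}) means that the metrics agree and
\begin{equation}\label{eq:1.7}
A^{(2)}=A^{(1)}-i\gamma^{-1}\nabla_x\gamma,\qquad V^{(2)}=V^{(1)}+i\gamma^{-1}\partial_t\gamma .
\end{equation}
In other words, the electromagnetic fields agree, and so do the Aharonov-Bohm factors
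$\exp i\oint(A\cdot dx-V\,dt)$ of all loops in space-time. For gauge equivalent scatterers we
have $W_\pm^{(2)}=\gamma_\infty W_\pm^{(1)}$, hence $S^{(1)}=S^{(2)}$. The inverse problem is to
prove the converse.

For scatterers at rest, the converse was proved in \cite{EIO10} and \cite{EI11} when the
principal parts $A_0$ agree, with a decay condition if $n=2$. Arbitrary obstacles can be
treated there by the boundary control method (\cite{Be87}, \cite{BK92}, \cite{KKL01}). The
Schr\"odinger equation is brought within reach of that method by passing to the spectral
data (cf. \cite{KKLM04}), which requires $H$ to be independent of $t$.

The effect of Aharonov and Bohm also has an electric part, which is time-dependent by
nature (cf. \cite{Es15}). Eskin \cite{Es08} solved the corresponding inverse boundary value
problem under geometric conditions on the obstacles. Time-dependent potentials have also
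been recovered on simple manifolds \cite{KT20} and in the whole space \cite{CR24}, and Jia
\cite{Ji26} recently recovered a class of time-dependent metrics from the scattering map.
These results rest on ray transforms, on lens rigidity or on explicit exponential
solutions. They do not reach a cavity which no ray enters. For hyperbolic equations, Eskin
\cite{Es07} extended the boundary control method to coefficients analytic in $t$. We know of
no earlier uniqueness theorem for time-dependent linear Schr\"odinger equations in arbitrary
geometry, and the aim of this article is to prove one.

We introduce a second time variable $s$ and apply the boundary control method to
$\partial_s^2+K$, where $K=D_t+H(t)$ is the operator of Howland \cite{Ho74}. Since $K$ is not
bounded below, this wave equation is ill-posed in Sobolev spaces. However, it can be solved
in ultradistributions of $t$, and its waves travel with speed $1$ in $x$ and speed $0$ in
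$t$. The order $2$ arises as follows. At negative energy $-k^2$, tunneling over a distance $L$
gives a signal of size $e^{-kL}$, while the transitions caused by the time dependence are of
size $\exp(-ck^{2/\sigma_0})$. The same threshold occurs in the unique continuation theorem of
Filippas, Laurent and L\'eautaud \cite{FLL}. We need a theorem with the sharp speed of
propagation and with a time-dependent principal part. It is an analog of Tataru's theorem
\cite{Ta95}, and is proved in \S4.

\section{Inverse scattering problem}

Our main result on scattering is the following.

\begin{theorem}\label{theo:2.1}
Let $(\Omega^{(j)}(t),H^{(j)}(t))$, $j=1,2$, be time-dependent scatterers with
$A_0^{(1)}=A_0^{(2)}$. When $n=2$, assume also that $A_1^{(1)}-A_1^{(2)}$ and
$V_\infty^{(1)}-V_\infty^{(2)}$ are $O(|x|^{-N})$ for all $N$. Then $S^{(1)}=S^{(2)}$ if and only
if the scatterers are gauge equivalent. If both metrics are Euclidean, $S^{(1)}=S^{(2)}$
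implies that $\Omega^{(1)}(t)=\Omega^{(2)}(t)$ for all $t$ and that (\ref{eq:1.7}) holds.
\end{theorem}

The assumptions at infinity are those of \cite[Theorem 2.1]{EI11}, and they serve only to
apply that theorem to $H^{(j)}_\infty$. The time-dependent part is handled by the next
theorem, whose proof occupies \S\S3--5.

\begin{theorem}\label{theo:2.2}
Let $H^{(j)}(t)$ be admissible on $M_j$, $j=1,2$. Let $O$ be a nonempty open set contained in
both $M_1^\circ$ and $M_2^\circ$, with $dm_1=dm_2$ on $O$, and let $I$ be a nonempty open interval.
Suppose that
\begin{equation}\label{eq:2.1}
(U^{(1)}(t,t')\phi,\psi)=(U^{(2)}(t,t')\phi,\psi),\qquad t,t'\in I,\quad\phi,\psi\in L^2(O).
\end{equation}
Then $H^{(1)}$ and $H^{(2)}$ are gauge equivalent for $t\in I$. The maps
$\Phi_t:(M_1,g_1(t))\to(M_2,g_2(t))$ are isometries, and $\Phi_t$ is the identity and
$\gamma=1$ on $O$.
\end{theorem}

To pass from $S$ to (\ref{eq:2.1}) we use a lemma of Rellich type. In the rest of this
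section $O=\{|x|>R\}$.

\begin{lemma}\label{lma:2.3}
Let $w\in C(\R;L^2(O))$ satisfy $(D_t+H_\infty)w=0$ in $\R\times O$. Suppose that $w=0$ for
$t\leq t_1$ and $w=e^{-itH_\infty}\psi|_O$ for $t\geq t_2$, where $\psi$ is orthogonal to the
range of $W_\pm$. Then $w=0$. The same holds with the direction of time reversed.
\end{lemma}

{\bf Proof:} The function $\widehat w(E)=\int e^{iEt}w(t)\,dt$ is analytic in $\im E>0$ with
values in $L^2(O)$, and $(H_\infty-E)\widehat w=0$ in $O$. The spectral support of $\psi$ lies in
$(-\infty,0]$, so $\widehat w$ continues analytically across $(0,\infty)$. Since $V_\infty$ and
$dA_\infty$ are $o(|x|^{-1})$, a square integrable solution with $E>0$ vanishes near infinity
\cite{IU71}, hence in $O$ by elliptic unique continuation. Therefore $\widehat w\equiv0$. \qed

\medskip
{\bf Proof of Theorem \ref{theo:2.1}:} Suppose that $S^{(1)}=S^{(2)}$. We first show that, for
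any scatterer,
\begin{equation}\label{eq:2.2}
W_+^*W_-=\mbox{s-}\lim_{\tau\to\infty}e^{i\tau H_0}Se^{-i\tau H_0}.
\end{equation}
Let $u_\tau(t)=e^{-i(t+\tau)H_\infty}W_-\phi$ with $\phi\in H^2(\R^n)$. By absolute continuity,
$u_\tau(t)\to0$ in $H^1$ on bounded sets. Take a smooth $\zeta(x)$ equal to $0$ for $|x|\leq R$
and to $1$ near infinity. Then $(D_t+H(t))\zeta u_\tau=[H_\infty,\zeta]u_\tau\to0$ in
$L^1([-T,T];L^2)$. Hence $U(T,-T)u_\tau(-T)-u_\tau(T)\to0$, which gives (\ref{eq:2.2}).

Thus $H_\infty^{(1)}$ and $H_\infty^{(2)}$ have the same scattering matrices. Under our
assumptions at infinity, \cite[Theorem 2.1]{EI11} states that their domains then coincide and
that $\gamma_\infty H_\infty^{(1)}=H_\infty^{(2)}\gamma_\infty$ for a smooth $\gamma_\infty$ of modulus
$1$. Since $\nabla\gamma_\infty=O(|x|^{-1-\e_0})$, this function has a limit at infinity, which we
normalize to be $1$. Then $W_\pm^{(2)}=\gamma_\infty W_\pm^{(1)}$.

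Let $\psi$ be in the range of $W^{(1)}_\pm$, and put
$$
w(t)=\gamma_\infty U^{(1)}(t,-T)\psi-U^{(2)}(t,-T)\gamma_\infty\psi .
$$
This is defined in $O$ for all $t$, and in $\Omega$ for $|t|\geq T$. It vanishes for $t\leq-T$.
By (\ref{eq:1.4}), $w(T)$ is orthogonal to the range of $W_\pm^{(2)}$. Lemma \ref{lma:2.3} gives
$w=0$ in $\R\times O$.

Next let $\phi\in L^2(O)$ and $t'\in\R$. Put
$$
w'(t)=\gamma_\infty U^{(1)}(t,t')\phi-U^{(2)}(t,t')\gamma_\infty\phi\quad(t\leq t'),
\qquad w'(t)=0\quad(t\geq t').
$$
We may enlarge $T$ so that $t'\geq-T$. For $\psi$ as above,
$(w'(-T),\gamma_\infty\psi)=(\gamma_\infty\phi,w(t'))=0$. Lemma \ref{lma:2.3} with time reversed
gives $w'=0$ in $\R\times O$. Taking adjoints for $t>t'$, we see that
$\gamma_\infty U^{(1)}(t,t')\gamma_\infty^{-1}$ and $U^{(2)}(t,t')$ agree on $O\times O$ for all
$t,t'$.

Transport both operators to $\overline\Omega$ and conjugate the first by $\gamma_\infty$, which
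preserves admissibility. Theorem \ref{theo:2.2} with $I=\R$ yields (\ref{eq:1.6}), with
$\Phi_t$ the identity and $\gamma=\gamma_\infty$ on $O$. At any time when both metrics are
Euclidean, $\Phi_t$ is a local Euclidean isometry of a connected domain fixing $O$, hence the
identity. This applies in particular for $|t|\geq T$, and then the first equation in
(\ref{eq:1.7}) gives $\gamma=\gamma_\infty$. \qed

\section{The auxiliary wave equation}

Let $H(t)$ be admissible on $M$, and let $d_t$ be the distance of $g(t)$. We may assume that
$\sigma_0>1$. Fix $\sigma$ and $\theta$ such that
\begin{equation}\label{eq:3.1}
\frac12<\frac1\sigma<\theta<\min\Big(\frac23,\frac1{\sigma_0}\Big).
\end{equation}
Cutoff functions of $t$ are always taken of Gevrey order $\sigma_0$. For a smooth function
$a(t)$ with values in a Banach space, put
$$
|a|_{\rho,t}=\sum_{j\geq0}\frac{\rho^j\|a^{(j)}(t)\|}{(j!)^\sigma},\qquad
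|a|_\rho=\sup_t|a|_{\rho,t}.
$$
The Leibniz rule and the bound $(j+1)^\sigma x^j\leq C(1-x)^{-\sigma}$ for $0<x<1$ give
\begin{equation}\label{eq:3.2}
|ab|_{\rho,t}\leq|a|_{\rho,t}|b|_{\rho,t},\qquad
|a'|_{\rho',t}\leq C\rho^{-1}(1-\rho'/\rho)^{-\sigma}|a|_{\rho,t}\quad(\rho'<\rho).
\end{equation}

Let $\cL$ be the space of $f\in L^2(\R\times M)$ with bounded support in $t$. Let $\cG$ consist
of the smooth functions $h:\R\to L^2(M)$ in $\cL$ with $|h|_\rho<\infty$ for some $\rho>0$. For
$f\in\cL$ put
$$
f^\flat(t)=U(0,t)f(t),\qquad
\widetilde f(\kappa)=(2\pi)^{-1/2}\int e^{-i\kappa t}f^\flat(t)\,dt .
$$
If $f\in C^1(\R;\cD)$, then $(Kf)^\flat=D_tf^\flat$. Thus $f\mapsto\widetilde f$ diagonalizes $K$.

We begin with an approximate resolvent at large negative energy. It is obtained by
optimal truncation, as in adiabatic theory (cf. \cite{Ne93}).

\begin{lemma}\label{lma:3.1}
Let $I_0$ be a compact interval, $\rho>0$ and $0<\delta<1$. There are $c,C,k_0>0$ with the
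following property. If $h\in\cG$ vanishes outside $I_0\times\omega$ and $k\geq k_0$, there is
$v_k\in C^\infty(\R;\cD)$, supported in $I_0$, such that $(K+k^2)v_k=h+r_k$ and
\begin{equation}\label{eq:3.3}
\|r_k(t)\|\leq Ce^{-ck^{2/\sigma}}|h|_\rho,\qquad
\|e^{(1-\delta)k\,d_t(\cdot,\omega)}v_k(t)\|\leq C|h|_\rho .
\end{equation}
\end{lemma}

{\bf Proof:} Let $R(t)=(H(t)+k^2)^{-1}$, and put
$$
v_k=R\sum_{j=0}^{N-1}(-D_tR)^jh,\qquad r_k=-(-D_tR)^Nh .
$$
The equation and the assertion on the support are clear. Fix $t_0\in I_0$ and $\ell>0$, and
let $\psi=(1-\delta)\min(d_{t_0}(\cdot,\omega),\ell)$. Put $H^\psi(t)=e^{k\psi}H(t)e^{-k\psi}$, and
equip $H_0^1$ with the norm $(\|du\|^2+k^2\|u\|^2)^{1/2}$. The real part of the form of
$H^\psi(t_0)+k^2$ is (\ref{eq:1.2}) plus $k^2\int(1-|d\psi|^2_{g(t_0)})|u|^2dm$. Hence this form
is coercive for large $k$, uniformly in $k,t_0,\psi$. By (\ref{eq:1.3}), $\partial_t^jH^\psi$ has
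norm at most $C^{j+1}(j!)^\sigma$ from $H_0^1$ to its dual, with the same uniformity.

After decreasing $\rho$, we can therefore invert the Taylor series of $H^\psi+k^2$ at $t_0$ by
a Neumann series in the norm $|\cdot|_{\rho,t_0}$. This gives
$|e^{k\psi}Re^{-k\psi}|_{\rho,t_0}\leq Ck^{-2}$ as operators in $L^2(M)$. We have $e^{k\psi}h=h$.
Decreasing the radius from $\rho$ to $\rho/2$ in $N$ equal steps, we get from (\ref{eq:3.2})
$$
\|e^{k\psi}((D_tR)^jh)(t_0)\|\leq(C_1N^\sigma k^{-2})^j|h|_\rho,\qquad 0\leq j\leq N .
$$
Choose $N$ to be the largest integer with $C_1N^\sigma k^{-2}\leq e^{-1}$, and let
$\ell\to\infty$. \qed

\medskip
We have $(\kappa+k^2)\widetilde v_k=\widetilde h+\widetilde r_k$. Taking $\kappa=-k^2$, we obtain
\begin{equation}\label{eq:3.4}
\|\widetilde h(\kappa)\|\leq Ce^{-c|\kappa|^{1/\sigma}}|h|_\rho,\qquad\kappa\leq0 .
\end{equation}
Consider the entire function
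$$
G(z)=\sum_{j\geq0}\frac{(-z/4)^j}{j!\,(j+4)!}=16z^{-2}J_4(\sqrt z).
$$
The usual bounds for Bessel functions give
\begin{equation}\label{eq:3.5}
|G^{(j)}(z)|\leq C(1+|z|)^{-2-j/2}e^{|\im\sqrt z|},\qquad j=0,1,2.
\end{equation}
For $f,h\in\cL$, at least one of which is in $\cG$, we define
$$
B_Y(f,h)=\int_{\R}G(Y\kappa)\,(\widetilde f(\kappa),\widetilde h(\kappa))\,d\kappa,\qquad Y\geq0 .
$$
The integral converges by (\ref{eq:3.4}), since $1/\sigma>1/2$. It is continuous in $Y$, and
$B_Y(h,f)=\overline{B_Y(f,h)}$ and $B_0(f,h)=(f,h)/4!$. The next lemma expresses the finite speed
of propagation.

\begin{lemma}\label{lma:3.2}
Let $h\in\cG$ vanish outside $I_0\times\omega$, and let $f\in\cL$ vanish on
$\{(t,x):t\in I_0,\ d_t(x,\omega)<L\}$. Then $B_Y(f,h)=0$ for $0\leq Y<L^2$. In particular,
$B_Y(f,h)=0$ for all $Y$ if $f=0$ on $I_0\times M$.
\end{lemma}

{\bf Proof:} Put $c_h(\lambda)=\int(f^\flat(t+\lambda),h^\flat(t))\,dt$, which is continuous with
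compact support. Then $(\widetilde f(\kappa),\widetilde h(\kappa))=m_+(\kappa)+m_-(\kappa)$, where
$$
m_\pm(z)=\frac1{2\pi}\int_{\mp\lambda>0}e^{-iz\lambda}c_h(\lambda)\,d\lambda
$$
is entire and is bounded in $\pm\im z\geq0$. Take $\delta$ such that $L'=(1-\delta)L>\sqrt Y$,
and apply Lemma \ref{lma:3.1}. We have $c_h=(D_\lambda+k^2)c_{v_k}-c_{r_k}$. Since $2/\sigma>1$,
(\ref{eq:3.3}) gives
$$
m_\pm(-k^2)=\mp\frac i{2\pi}(f,v_k)+O(e^{-ck^{2/\sigma}})=O(e^{-kL'}).
$$
Thus $m_+(z)e^{-iL'\sqrt z}$ is bounded on the real axis and has order at most $1/2$ in the
upper half-plane. By the Phragm\'en-Lindel\"of theorem it is bounded there. For $Y>0$,
(\ref{eq:3.5}) shows that $G(Yz)m_+(z)=O(|z|^{-2})$ in this half-plane, so its integral over
$\R$ is zero. The term $m_-$ is treated in the lower half-plane, and the case $Y=0$ follows by
continuity. \qed

\medskip
Fix $f\in\cL$ supported in $I_0\times M$. The functional $F(Y):h\mapsto B_Y(f,h)$ on $\cG$ is an
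ultradistribution in $t$ with values in $L^2(M)$. By Lemma \ref{lma:3.2} it is supported in
$I_0$. We say that an ultradistribution $u$ is {\it moderate} in a Hilbert space $E$ if its
Fourier transform in $t$ satisfies
$$
\|\widehat u(\tau)\|_E\leq Ce^{C|\tau|^{1/\sigma}} .
$$
Let $\chi(t)$ be a cutoff function equal to $1$ near $I_0$. For $\phi\in L^2(M)$ we have
$|\chi e^{i\tau t}\phi|_\rho\leq Ce^{C|\tau|^{1/\sigma}}\|\phi\|$. Testing on these functions and
using (\ref{eq:3.4}), we see that $F(Y)$ is moderate in $L^2(M)$, locally uniformly in $Y$.

Moderateness is preserved by $D_t$. It is also preserved by multiplication by a compactly
supported operator function of Gevrey order $\sigma_0$. Indeed, the Fourier transform of such a
function is $O(\exp(-c|\tau|^{1/\sigma_0}))$, and $|\tau|^{1/\sigma}$ is subadditive.

\begin{lemma}\label{lma:3.3}
For $s+y>0$ put $v(s,y)=(s-y)^4F(s^2-y^2)$ if $s>y$, and $v(s,y)=0$ if $s\leq y$. Then
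\begin{equation}\label{eq:3.6}
(\partial_s^2-\partial_y^2+D_t+H(t))v=0,
\end{equation}
and $v$ is moderate in $H^2(N)$ for every relatively compact open subset $N$ of
$\{s+y>0\}\times M^\circ$.
\end{lemma}

{\bf Proof:} Let $a=s-y$, $b=s+y$ and $\Gamma=a_+^4G(ab\kappa)$. The power series of $G$ shows
that $(4\partial_a\partial_b+\kappa)\Gamma=0$. By (\ref{eq:3.5}), $\Gamma$ is $C^2$ in $(a,b)$, and its
derivatives of order at most $2$ are bounded by $C\exp(C\sqrt{\max(-\kappa,0)})$, locally
uniformly in $b>0$. Hence these derivatives of $v$ are moderate in $L^2(M)$, locally uniformly
in $(s,y)$.

If $h\in\cG$ is of Gevrey order $\sigma$ with values in $\cD$, then $Kh\in\cG$ and
$\widetilde{Kh}=\kappa\widetilde h$. This proves (\ref{eq:3.6}) against such $h$. For a fixed large
$k$, $\chi R(t):L^2(M)\to\cD$ is of Gevrey order $\sigma_0$. Taking test functions of the form
$\chi Rh$ with $h\in\cG$, we obtain
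$$
v=\chi R\,(k^2-D_t-\partial_s^2+\partial_y^2)v .
$$
So $v$ is moderate in $\cD$, locally uniformly in $(s,y)$. The mixed derivatives are then
controlled by interior regularity for the Laplacian in $(s,y,x)$. \qed

\section{Unique continuation}

We first prove a local statement. A moderate $v$ is said to vanish on an open set if
$\widehat v(\tau)$ vanishes there for all $\tau$.

\begin{lemma}\label{lma:4.1}
Let $L(t)$ be a second order differential operator near $x_0\in\R^d$, symmetric with respect to
a fixed smooth density, with positive principal symbol $|\xi|_t^2$. Assume that its coefficients
satisfy (\ref{eq:1.3}) and coincide with those of a fixed operator for large $|t|$. Let $v$ be
moderate in $H^2$ near $(s_0,x_0)$, and let
$$
(\partial_s^2+D_t+L(t))v=0 .
$$
Suppose that $v=0$ for $s<\varphi(x)$, where $\varphi$ is smooth, $\varphi(x_0)=s_0$, and
$|d\varphi(x_0)|_t>1$ for all $t$. Then $v=0$ near $(s_0,x_0)$.
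\end{lemma}

{\bf Proof:} Subtracting $|x-x_0|^2$ from $\varphi$, we may assume that
$s-\varphi(x)\geq|x-x_0|^2$ on the support of $v$. Fix a ball $N$ about $x_0$ on which
$q=|d\varphi|_t^2-1\geq q_0>0$ for all $t$. We shall choose a large $\Lambda$, then a small
$\delta$, and let $\mu\to\infty$. The constants $C$ below are independent of these three
parameters, and $C_\delta$ may depend on $\delta$. Norms are taken in $L^2(\R_t\times N)$.

{\it Step 1. The Laplace transform.} Let $\zeta$ be a smooth function equal to $1$ on
$(-\infty,\delta]$ and to $0$ on $[2\delta,\infty)$. Put
$$
w_0(k)=\int e^{-k(s-\varphi(x))}\zeta(s-\varphi(x))\,v\,ds,\qquad k\in\C .
$$
This is entire in $k$, and has compact support in $N$ if $\delta$ is small. Let
$$
P(k)=e^{k\varphi}(D_t+L+k^2)e^{-k\varphi}=Q+kX-k^2q,
$$
where $Q=D_t+L$ is symmetric and $X=[\varphi,L]$ is skew-symmetric of first order. Then
$e(k)=P(k)w_0(k)$ is the Laplace transform of a commutator term supported in
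$\delta\leq s-\varphi\leq2\delta$.

{\it Step 2. A weight in the frequency $\tau$.} Put
$$
\omega(\tau)=(\mu^3+\tau^2)^{\theta/2},\qquad\Theta=e^{-\omega(D_t)},\qquad w=\Theta w_0,
$$
$$
\|w\|_{2,k}=\|\nabla_x^2w\|+\langle k\rangle\|\nabla_xw\|+\langle k\rangle^2\|w\|.
$$
Since $\omega\geq|\tau|^\theta$ and $\theta>1/\sigma$, the moderateness of $v$ gives
\begin{equation}\label{eq:4.1}
\|w\|_{2,k}+\|D_tw\|\leq C_\delta\langle k\rangle^2e^{2\delta\max(-\re k,0)},\qquad k\in\C .
\end{equation}
In the disk $\Delta_\mu=\{|k-\mu|\leq\mu/2\}$ it also gives
\begin{equation}\label{eq:4.2}
\|\Theta e\|\leq C_\delta e^{-\delta\mu/2},\qquad
\|D_tw\|\leq\mu^2\|w\|+C_\delta e^{-\delta\mu/2}.
\end{equation}
For the second bound, note that the part $|\tau|>\mu^2$ is $O(\exp(-\mu^{2\theta}/2))$, and that
$2\theta>1$.

Put $\eta=3(1-\theta)/2$, so that $\eta>1/2$ by (\ref{eq:3.1}). We have
$$
|\omega(\tau)-\omega(\tau')|\leq\min\big(|\tau-\tau'|^\theta,\ \mu^{-\eta}|\tau-\tau'|\big).
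$$
Let $c(t,x)$ be a coefficient of $L$, $X$ or $q$. On the Fourier side, $\Theta c\Theta^{-1}-c$ has
the kernel $(2\pi)^{-1}\widehat c(\tau-\tau')(e^{\omega(\tau')-\omega(\tau)}-1)$. Since
$\theta<1/\sigma_0$, Schur's test bounds its norm by $C\mu^{-\eta}$, uniformly in $x$. As $\Theta$
commutes with $D_t$, we get
\begin{equation}\label{eq:4.3}
\|Pw\|\leq\|\Theta e\|+C\mu^{-\eta}\|w\|_{2,k}.
\end{equation}

{\it Step 3. An upper bound for $P^*w$.} The ellipticity of $L(t)$ implies
$$
\|w\|_{2,k}\leq C\big(\|Pw\|+\|D_tw\|+\langle k\rangle^2\|w\|\big).
$$
Combining this with (\ref{eq:4.2}) and (\ref{eq:4.3}), we get for $k\in\Delta_\mu$ and large $\mu$
\begin{equation}\label{eq:4.4}
\|w\|_{2,k}\leq C\mu^2\|w\|+C_\delta e^{-\delta\mu/2},\qquad
\|Pw\|\leq C\mu^{2-\eta}\|w\|+C_\delta e^{-\delta\mu/2}.
\end{equation}
The formal adjoint is $P^*=Q-\bar kX-\bar k^2q$, and
$$
[P^*,P]=(k+\bar k)[Q,X]+(\bar k^2-k^2)[Q,q]+|k|^2(k+\bar k)[X,q].
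$$
The three commutators have orders at most $2,1,0$ in $x$ and contain no derivative in $t$. Hence
$$
\big|\,\|Pw\|^2-\|P^*w\|^2\big|\leq C\langle k\rangle\big(\|\nabla_xw\|^2+\langle k\rangle^2\|w\|^2\big),
$$
first for smooth compactly supported functions and then for $w$ by density. Since $\eta>1/2$,
(\ref{eq:4.4}) gives
\begin{equation}\label{eq:4.5}
\|P^*w\|^2\leq C\mu^3\|w\|^2+C_\delta e^{-\delta\mu},\qquad k\in\Delta_\mu .
\end{equation}

{\it Step 4. A lower bound for $P^*w$.} Here we use the analyticity in $k$. Let $\beta=\Lambda\mu$,
let $d\nu$ be $e^{-|k-\mu|^2/\beta}$ times the area measure on $\C$, and write
$\|u\|_\nu^2=\int\|u\|^2d\nu$. The operator $a=\partial_{\bar k}$ has the adjoint
$a^*=-\partial_k+(\bar k-\mu)/\beta$, and $[a,a^*]=1/\beta$. Thus
$$
\|a^*u\|_\nu^2=\|au\|_\nu^2+\beta^{-1}\|u\|_\nu^2
$$
for functions whose derivatives grow at most exponentially. We apply this to $u=P(k)^*w(k)$,
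which satisfies $a^3u=0$. First,
$$
\|a^2u\|_\nu^2=(au,a^*a^2u)_\nu\leq\beta^{-1/2}\|au\|_\nu\|a^2u\|_\nu .
$$
Consequently $\|a^*au\|_\nu^2\leq2\beta^{-1}\|au\|_\nu^2$. Since $\|au\|_\nu^2=(u,a^*au)_\nu$, we obtain
$\beta\|au\|_\nu^2\leq2\|u\|_\nu^2$.

Now $au=-(X+2\bar kq)w$, and $X$ is skew-symmetric. Therefore $-\re(au,w)=2\re k\,(qw,w)$, so that
$\|au\|\geq q_0\mu\|w\|$ in $\Delta_\mu$. We have proved
\begin{equation}\label{eq:4.6}
q_0^2\Lambda\mu^3\int_{\Delta_\mu}\|w\|^2d\nu\leq2\int_{\C}\|P^*w\|^2d\nu .
\end{equation}

{\it Step 5. Conclusion.} Choose $\Lambda>4C/q_0^2$, with $C$ from (\ref{eq:4.5}), and then choose
$\delta\leq1/(16\Lambda)$. Outside $\Delta_\mu$ we have
$$
4\delta\max(-\re k,0)\leq4\delta|k-\mu|\leq|k-\mu|^2/(2\beta).
$$
By (\ref{eq:4.1}), this region contributes $O(e^{-c\mu})$ to the right-hand side of (\ref{eq:4.6}),
with $c>0$. Inside $\Delta_\mu$ we use (\ref{eq:4.5}) and absorb its first term on the left. It
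follows that $\int_{\Delta_\mu}\|w\|^2d\nu=O(e^{-c\mu})$, with a new $c>0$. Since $\|w(k)\|^2$ is
subharmonic, $\|w(\mu)\|^2=O(e^{-c\mu})$.

Finally, $\omega(\tau)\leq\mu^{3\theta/2}+|\tau|^\theta$ and $3\theta/2<1$. Hence the function
$e^{-|D_t|^\theta}w_0(k)$, which does not depend on $\mu$, is $O(e^{-c'k})$ on the positive axis for
some $c'>0$. It is the Laplace transform of an $L^2$ function of $s-\varphi$ supported in
$[0,2\delta]$. By the Phragm\'en-Lindel\"of and Paley-Wiener theorems, that function vanishes for
$s-\varphi<c'$. \qed

\medskip
We can now prove a converse of Lemma \ref{lma:3.2}.

\begin{lemma}\label{lma:4.2}
Let $f\in\cL$ be supported in $I_0\times M$, and let $I_1$ be an open interval containing $I_0$.
Let $g_*$ be a metric on $M$, with distance $d_*$, such that $g(t)\leq g_*$ for $t\in I_1$. Let
$\omega\subset M$ be open. Suppose that $B_Y(f,h)=0$ for $0\leq Y<L^2$ and all $h\in\cG$ vanishing
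outside $I_1\times\omega$. Then $f=0$ where $d_*(x,\omega)<L$.
\end{lemma}

{\bf Proof:} Since $F(Y)$ is supported in $I_0$, the assumption says that $F(Y)$ vanishes on
$\omega$ for $Y<L^2$. Let $\Sigma$ be the support of $F$ in $[0,\infty)\times M^\circ$, and put
$$
\varrho(x)=\inf\{Y:(Y,x)\in\Sigma\}\in[0,\infty].
$$
This function is lower semicontinuous, and $\varrho\geq L^2$ on $\omega\cap M^\circ$. We claim that if
$\phi$ is smooth, $\phi\leq\varrho$ near $x_0$ and $\phi(x_0)=\varrho(x_0)$, then
\begin{equation}\label{eq:4.7}
|d\phi(x_0)|_{g_*}^2\leq4\phi(x_0).
\end{equation}

Suppose not. Take $t_0\in I_0$ and a cutoff function $0\leq\chi\leq1$ supported in $I_1$ and equal to
$1$ near $I_0$. The function $v$ of Lemma \ref{lma:3.3} is supported in $I_0$, so (\ref{eq:3.6})
remains true with $H(t)$ replaced by $H(t_0+\chi(t)(t-t_0))$. Near $y=1$, $x=x_0$,
$s=(1+\phi(x_0))^{1/2}$, the function $v$ vanishes for $s<\varphi(y,x)=(y^2+\phi(x))^{1/2}$. At this
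point, for all $t$,
$$
|d\varphi|_t^2\geq\frac{1+|d\phi(x_0)|_{g_*}^2/4}{1+\phi(x_0)}>1 .
$$
We apply Lemma \ref{lma:4.1} with $(y,x)$ as the space variable, and find that $v=0$ near this
point. Since $F$ is continuous in $Y$, it follows that $(\varrho(x_0),x_0)\notin\Sigma$, even when
$\varrho(x_0)=0$. This is impossible because $\Sigma$ is closed, and (\ref{eq:4.7}) is proved.

Next let $N\subset M^\circ$ be a small normal ball for $g_*$, with center $x_1$ and radius $r$. Let
$x_2\in N$ and $\varrho(x_2)<\infty$. Take $\e>0$ and a smooth function $p$ on $[0,r)$ with $p(0)=0$,
$p'>1$ and $p\to\infty$ at $r$. The function
$$
(\varrho(x)+\e^2)^{1/2}+p(d_*(x,x_1))
$$
attains its minimum $m$ at some $x_0\in N$. If $x_0\neq x_1$, then
$\phi=(m-p(d_*(\cdot,x_1)))^2-\e^2$ touches $\varrho$ from below at $x_0$, and there
$|d\phi|_{g_*}^2=4(\phi+\e^2)p'^2>4\phi$. This contradicts (\ref{eq:4.7}), so $x_0=x_1$. Letting $\e\to0$
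and varying $p$, we get
$$
\sqrt{\varrho(x_1)}\leq\sqrt{\varrho(x_2)}+d_*(x_1,x_2).
$$
Summing along paths in $M^\circ$ gives $\sqrt{\varrho(x)}\geq L-d_*(x,\omega)$. Finally,
$F(0)=f/4!$ vanishes where $\varrho>0$. \qed

\section{The local inverse problem}

In this section we prove Theorem \ref{theo:2.2}. We may assume that $0\in I$, and we use the same
exponents (\ref{eq:3.1}) for both operators.

We first show that the spaces $U^{(j)}(0,t)L^2(O)$, $t\in I$, span a dense subspace of $L^2(M_j)$.
Let $\psi$ be orthogonal to them. Put $f(t)=U^{(j)}(t,0)\psi$ on a compact interval $I_0\subset I$ of
positive length, and $f=0$ elsewhere. Then $\widetilde f(\kappa)$ is a multiple of $\psi$, so
$B_Y(f,h)=0$ for all $Y$ and all $h\in\cG$ vanishing outside $I\times O$. By Lemma \ref{lma:4.2},
$\psi=0$.

By (\ref{eq:2.1}), the inner products of the vectors $U^{(j)}(0,t)\phi$, $\phi\in L^2(O)$, do not depend
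on $j$. Hence there is a unitary operator $Z(0):L^2(M_1)\to L^2(M_2)$ taking $U^{(1)}(0,t)\phi$ to
$U^{(2)}(0,t)\phi$. Put
$$
Z(t)=U^{(2)}(t,0)Z(0)U^{(1)}(0,t).
$$
This family is strongly continuous, and $Z(t)\phi=\phi$ for $t\in I$, $\phi\in L^2(O)$. Moreover
$(Zf)^\flat=Z(0)f^\flat$, and therefore
\begin{equation}\label{eq:5.1}
B_Y^{(2)}(Zf,Zh)=B_Y^{(1)}(f,h)
\end{equation}
whenever both sides are defined. It remains to show that $Z(t)$ has the form (\ref{eq:1.5}). As
in the boundary control method, we do so by comparing domains of influence and continuing step by
step (cf. \cite{KKL01}). Fix $t_0\in I$, and let $d_j$ be the distance of $g_j(t_0)$.

\begin{lemma}\label{lma:5.1}
Let $\omega_j\subset M_j$ be nonempty open sets such that $Z(t)^{-1}L^2(\omega_2)\subset L^2(\omega_1)$
for $t$ near $t_0$. If $0<L'<L$, then for $t$ near $t_0$
$$
1_{\{d_2(\cdot,\omega_2)<L'\}}\,Z(t)\,1_{\{d_1(\cdot,\omega_1)\geq L\}}=0 .
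$$
The same holds with $M_1$ and $M_2$ interchanged.
\end{lemma}

{\bf Proof:} Take $\e>0$ with $(1-\e)L>(1+\e)L'$. Choose an interval $I_1$ about $t_0$ on which the
inclusion holds and
$$
g_1(t)\geq(1-\e)^2g_1(t_0),\qquad g_2(t)\leq(1+\e)^2g_2(t_0).
$$
Let $f=\chi(t)\phi(x)$, where $\chi$ is a cutoff function supported in $I_1$ and equal to $1$ near
$t_0$, and $\phi\in L^2(M_1)$ vanishes where $d_1(\cdot,\omega_1)<L$. Then $f$ belongs to the class $\cG$
of $M_1$.

Let $h$ belong to the class $\cG$ of $M_2$ and vanish outside $I_1\times\omega_2$. Then $Z^{-1}h\in\cL$
vanishes outside $I_1\times\omega_1$. We apply Lemma \ref{lma:3.2} on $M_1$, with $f$ as the Gevrey
function, so that no regularity of $Z^{-1}h$ is needed. Together with (\ref{eq:5.1}), it gives
$B_Y^{(2)}(Zf,h)=0$ for $\sqrt Y<(1-\e)L$. Now apply Lemma \ref{lma:4.2} on $M_2$ with
$g_*=(1+\e)^2g_2(t_0)$, and use the strong continuity of $Z(t)$. \qed

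\medskip
We say that $x_1\in M_1$ and $x_2\in M_2$ are {\it unrelated} if they have neighborhoods $N_1,N_2$ such
that $1_{N_2}Z(t)1_{N_1}=0$ for all $t$ near $t_0$. The related pairs form a closed set
$\Gamma\subset M_1\times M_2$.

\begin{lemma}\label{lma:5.2}
The set $\Gamma$ is the graph of an isometry of $(M_1,d_1)$ onto $(M_2,d_2)$ which maps $M_1^\circ$ onto
$M_2^\circ$ and is the identity on $O$.
\end{lemma}

{\bf Proof:} Let $x_2\in M_2$. Apply Lemma \ref{lma:5.1} with $\omega_1=\omega_2$ a small ball in $O$ and
with $L'$ large. It shows that, for $t$ near $t_0$, $Z(t)^{-1}$ maps functions supported near $x_2$ to
functions supported in a fixed compact set. Let $\omega_1$ be any open set containing all points
related to $x_2$. A finite covering of the part of this compact set outside $\omega_1$ gives a
neighborhood $\omega_2$ of $x_2$ such that $Z(t)^{-1}L^2(\omega_2)\subset L^2(\omega_1)$ for $t$ near $t_0$.

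In particular $\omega_1$ cannot be empty, so $x_2$ is related to some point. If $x_2$ is related only
to $x_1$, we take for $\omega_1$ arbitrarily small balls about $x_1$. Lemma \ref{lma:5.1} then gives
\begin{equation}\label{eq:5.2}
d_1(x_1,y_1)\leq d_2(x_2,y_2),\qquad\forall(y_1,y_2)\in\Gamma .
\end{equation}
The same statements hold with the indices interchanged.

Call $(x_1,x_2)\in\Gamma$ {\it rigid} if equality holds in (\ref{eq:5.2}) for all $(y_1,y_2)\in\Gamma$.
By what we have shown, this happens if and only if $x_1$ and $x_2$ are related only to each other.
The rigid pairs form a closed set, which contains $(z,z)$ for $z\in O$. Let $E$ be the largest open
subset of $M_1^\circ$ whose points $z$ belong to rigid pairs $(z,\Phi(z))$ with $\Phi(z)\in M_2^\circ$.
Then $E\supset O$, and $\Phi$ preserves distances on $E$. We show that $E$ is closed in $M_1^\circ$.

Let $x_1\in\overline E\cap M_1^\circ$. By completeness, $x_1$ belongs to a rigid pair $(x_1,x_2)$. Let $N_j$
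be the ball of radius $r$ about $x_j$, with $r$ so small that $N_1$ is geodesically convex. A point
$y\in N_1$ is determined by its distances to the points of the nonempty open set $E\cap N_1$, because
$$
y=\exp_z\big(-\tfrac12\nabla_zd_1(z,y)^2\big),\qquad z\in E\cap N_1 .
$$
If $y_2\in N_2$, every point related to $y_2$ lies in $N_1$ and has the distance $d_2(\Phi(z),y_2)$ from
each $z\in E$. Hence $y_2$ is related to exactly one point $\pi(y_2)$.

The map $\pi:N_2\to N_1$ is onto, since every point of $N_1$ is related to a point of $N_2$. It does not
increase distances, by (\ref{eq:5.2}). Thus ${\rm vol}\,N_1\leq{\rm vol}\,N_2$ for all small $r$, where
the volumes are Riemannian. If $x_2$ were a boundary point, the ratio
${\rm vol}\,N_2/{\rm vol}\,N_1$ would tend to $1/2$ as $r\to0$. So $x_2\in M_2^\circ$.

The set $\Phi(E\cap N_1)$ is open by invariance of domain. Decreasing $r$, we can therefore repeat the
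argument with the indices interchanged, and each point of $N_1$ is related to exactly one point. Hence
all related pairs in $N_1\times N_2$ are rigid, and $x_1\in E$. It follows that $E=M_1^\circ$. The lemma
follows by closedness and symmetry. \qed

\medskip
{\bf Proof of Theorem \ref{theo:2.2}:} Let $\Phi_t$ be the isometry given by Lemma \ref{lma:5.2} at the
time $t\in I$. It is smooth in $M_1^\circ$ by the Myers-Steenrod theorem, and
$$
\Phi_t(\exp_z^{g_1(t)}\xi)=\exp_{\Phi_t(z)}^{g_2(t)}(d\Phi_t\,\xi).
$$
If $\Phi$ is smooth in $(t,x)$ near $(t_0,z)$, this formula shows that it is smooth near $(t_0,x)$ for
every $x$ in a normal ball about $z$. Starting from $O$, we obtain smoothness in $I\times M_1^\circ$. At a
boundary point $x$ we use the same formula with $z$ on the inward normal. The geodesics from $z$ to the
points near $x$ are then transversal to the boundary, and we obtain smoothness up to the boundary.

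Let $Z_0(t):L^2(M_1)\to L^2(M_2)$ be the unitary change of variables by $\Phi_t$. By Lemma
\ref{lma:5.2}, $Z_0(t)^{-1}Z(t)$ is a unitary operator preserving $L^2(N)$ for each open set $N$. It
therefore commutes with all multiplication operators, and is the multiplication by a function
$\gamma_0(t,x)$ of modulus $1$. We have $Z_0^{-1}(D_t+H^{(2)})Z_0=D_t+H'$, where $H'(t)$ has smooth
coefficients and the same principal symbol as $H^{(1)}(t)$. From $(Zu)^\flat=Z(0)u^\flat$ and
$(Ku)^\flat=D_tu^\flat$ we get, in the sense of distributions,
\begin{equation}\label{eq:5.3}
(D_t+H')(\gamma_0u)=\gamma_0(D_t+H^{(1)})u,\qquad u\in C_0^\infty(I\times M_1^\circ).
\end{equation}
Take $u$ equal to $1$, and then to a coordinate $x_j$, near a given point. Subtraction gives
$[H',x_j]\gamma_0=\gamma_0\,[H^{(1)},x_j]1$. Hence each $\partial_{x_j}\gamma_0$ is the product of $\gamma_0$
and a function smooth up to the boundary. By (\ref{eq:5.3}) with $u=1$, so is $\partial_t\gamma_0$. Thus
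$\gamma_0$ is smooth up to the boundary, $Z=Z_0\gamma_0$ is a gauge transformation, and (\ref{eq:5.3}) is
(\ref{eq:1.6}). \qed

\bigskip
The restriction $\sigma_0<2$ is used essentially in Lemmas \ref{lma:3.2} and \ref{lma:4.1}. We do not
know whether Theorems \ref{theo:2.1} and \ref{theo:2.2} hold for coefficients which are only $C^\infty$
in $t$.

\end{document}
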